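\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\m}{{\bf m}}
\newcommand{\z}{{\bf z}}
\newcommand{\w}{{\bf w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\pf}{\noindent{\bf Proof:}\quad}
\newcommand{\epf}{\hfill$\triangleleft$\medskip}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Monodromy of rational functions]
{The monodromy of rational functions with prescribed critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the rational functions of degree $d$ with $n$ given critical points
of multiplicities $m_1,\dots,m_n$, up to linear-fractional transformations
of the target. Scherbak found the number $N$ of their classes for generic
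critical points. We prove that, for all $d$ and all multiplicities,
moving the critical points permutes the classes by the full symmetric group
$S_N$, and that for $N\geq 2$ some position of the points admits exactly $N-1$
classes.

It follows that every Schubert problem of lines in complex projective space
has the full symmetric group as its Galois group, as conjectured by Brooks,
Mart\'in del Campo and Sottile. For four critical points we locate a simple
branch point by a $p$-adic argument. The general case follows by letting
critical points collide.
\end{abstract}

\maketitle

\section{Introduction}

Fix positive integers $d$ and $\m=(m_1,\dots,m_n)$ with
$m_\infty=2d-2-\sum m_i\geq 0$. Let $Z\subset\C^n$ be the set of points
$\z=(z_1,\dots,z_n)$ with distinct coordinates. A complex rational function
of degree $d$ has {\it type} $(d,n;\m;\z)$ if its critical points in $\C$ are
$z_1,\dots,z_n$ and its local degree at $z_i$ is $m_i+1$. A {\it class} is an
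orbit of such functions under linear-fractional transformations of the target.

\medskip
Let $L_m$ be the irreducible $sl_2$-module of highest weight $m$, and let $N$
be the multiplicity of $L_{m_\infty}$ in $L_{m_1}\otimes\dots\otimes L_{m_n}$.
The main theorem of I.~Scherbak's paper \cite{S} says that there are exactly $N$
classes when $\z$ is generic; see also \cite{G}, \cite{EH}, \cite{O}. The set
$U\subset Z$ of points with $N$ classes is Zariski open and contains all real
points of $Z$, \cite{EGSV}, \cite{MTV}. Over $U$ the classes form an
$N$-sheeted covering. Let $G\subset S_N$ be its monodromy group, that is, the
Galois group of the problem. The count leaves open the following question.

\medskip
\centerline{\it Which permutations of the classes arise by moving the critical points?}

\bigskip\noindent{\bf Theorem.}\quad
{\it For all $d$, $n$ and $\m$ with $N\geq 1$, we have $G=S_N$.
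If $N\geq 2$, then for some $\z\in Z$ there are exactly $N-1$ classes of type
$(d,n;\m;\z)$.}

\bigskip\noindent{\bf Remarks:}
\begin{itemize}
\item For arbitrary $\m$, the strongest earlier result known to us is that $G$
is transitive, which follows from the work of F.~Liu and B.~Osserman \cite{LO}.
For $m_1=\dots=m_n=1$, S.~Liao and L.~Rybnikov \cite{LR} proved that $G$
contains the alternating group, provided the partition $(d-1,n+1-d)$ is neither
a hook nor self-transpose.
\item C.~Brooks, A.~Mart\'in del Campo and F.~Sottile \cite{BMS} proved that the
Galois group of a Schubert problem of lines contains the alternating group, and
conjectured that it is the symmetric group. The theorem proves this conjecture
over $\C$, using only flags that osculate a fixed rational normal curve
(Sec.~\ref{s61}).
\item By the second assertion, there is no type with $N\geq 2$ for which
genericity can be dropped from the theorem of \cite{S}.
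\end{itemize}

In Sec.~\ref{S2} we pass from classes to eigenvalues of the Gaudin operators and
reduce to $m_\infty=0$. There are then three steps.

\bigskip\noindent\underline{\it STEP 1.}\quad
For $n=4$ the covering is a projection of a smooth plane curve of degree $N$.
From this we deduce that $G$ is primitive (Sec.~\ref{S3}).

\bigskip\noindent\underline{\it STEP 2.}\quad
For $n=4$ and a suitable prime $p$, we find a branch point $p$-adically close
to a collision of two critical points, at which only two sheets meet. Thus $G$
contains a transposition (Sec.~\ref{S4}). The choice of $p$ uses a theorem of
S.~Nair and T.~Shorey \cite{NS}.

\bigskip\noindent\underline{\it STEP 3.}\quad
For $n\geq 5$ we gather all but three critical points into a small cluster. The
covering splits into four-point coverings, whose branch points separate to
first order in the size of the cluster (Sec.~\ref{S5}). The only exception is
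the case of five equal multiplicities, where the estimates of Step~2 separate
one branch point from the others.

\medskip
Consequences and related work are discussed in Sec.~\ref{S6}.

\section{The spectral variety: Gaudin operators}\label{S2}

\subsection{Classes and joint eigenvalues}\label{s21}
Let $X^+,X^-,X^0$ be the standard basis of $sl_2$, and put
$$
\Omega=X^+\otimes X^-+X^-\otimes X^++\tfrac12X^0\otimes X^0,\qquad
c(m)=\tfrac12m(m+2).
$$
Write $\Omega_{il}$ for $\Omega$ acting in the factors $i,l$ of
$L_{m_1}\otimes\dots\otimes L_{m_n}$, and $\Omega_{ii}=c(m_i)$. On
$L_a\subset L_{m_i}\otimes L_{m_l}$ we have $2\Omega_{il}=c(a)-c(m_i)-c(m_l)$.
The {\it Gaudin operators}
$$
H_i(\z)=\sum_{l\neq i}\frac{\Omega_{il}}{z_i-z_l}
$$
commute with each other and with $sl_2$. They satisfy
\begin{equation}\label{sums}
\sum_i H_i=0,\qquad \sum_i z_iH_i=\sum_{i<l}\Omega_{il},\qquad
\sum_i z_i^2H_i=\sum_{i\neq l}z_i\Omega_{il}.
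\end{equation}

We identify the class of a reduced fraction $g/f$ with the plane $V$ spanned by
$f$ and $g$, and choose $f$ nonzero at all $z_i$. By Sec.~3.1 of \cite{S}, $V$
is the solution space of
\begin{equation}\label{ode}
u''-\sum_i\frac{m_i}{x-z_i}\,u'+\sum_i\frac{q_i}{x-z_i}\,u=0,
\qquad q_i=m_i\frac{f'(z_i)}{f(z_i)}.
\end{equation}
Put $E_i=\sum_{l\neq i}\frac{m_im_l}{2(z_i-z_l)}-q_i$.

\begin{prop}\label{dict}
{\rm(\cite{MTV}, Sec.~6; for generic $\z$, \cite{SV})}\quad
For every $\z\in Z$, the map $V\mapsto(E_1,\dots,E_n)$ is a bijection from the
classes of type $(d,n;\m;\z)$ onto the joint eigenvalues of
$H_1(\z),\dots,H_n(\z)$ on the $N$-dimensional space of singular vectors of
weight $m_\infty$. \hfill$\triangleleft$
\end{prop}

So $U$ is the set where the joint spectrum is simple, and $G$ is the monodromy
group of the joint eigenvalues, which we call {\it sheets}.

\medskip
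If $m_\infty>0$, the substitution $x\mapsto 1/(x-z_{n+1})$ shows that the
covering for $n+1$ finite points of multiplicities $(\m,m_\infty)$ is a
pull-back of the covering for $\m$. The theorem for the former implies the
theorem for the latter. Hence {\it we assume from now on that $m_\infty=0$}.
The operators then act on the space $\Inv(\m)$ of invariants, where
$\sum_l\Omega_{il}=0$. Points of weight $0$, when they arise, are ignored.
For $n\leq 3$ we have $N\leq 1$, and there is nothing to prove.

\subsection{Smoothness}\label{s22}

\begin{prop}\label{smooth}
The set $\Sigma\subset Z\times\C^n$ of pairs formed by a point $\z$ and a joint
eigenvalue at $\z$ is a submanifold of dimension $n$.
\end{prop}

\pf Let $Y$ be the set of pairs $(\z,V)$, where $V$ is a plane of polynomials of
degree $\leq d$ containing, for each $i$, a nonzero multiple of
$(x-z_i)^{m_i+1}$. It is proper over $Z$. The Wronskian of $V$ has degree at most
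$2d-2=\sum m_i$, so it is proportional to $\prod(x-z_i)^{m_i}$. This forces $V$
to have degree $d$ and no base points. Thus the fibre of $Y$ over $\z$ is the
set of classes.

Locally $Y$ is given by $R^{(s)}(z_i)=0$, $1\leq s\leq m_i$, where $R=g/f$. The
differentials of these $2d-2$ equations are
$\dot R^{(s)}(z_i)+R^{(s+1)}(z_i)\dot z_i$. Here $f^2\dot R=\dot gf-g\dot f$ is
an arbitrary polynomial of degree $\leq 2d$. By interpolation, the differentials
with $s<m_i$ take arbitrary values. Those with $s=m_i$ are then adjusted by
$\dot z_i$, because $R^{(m_i+1)}(z_i)\neq0$. So $Y$ is smooth of dimension $n$.

The map $Y\to Z\times\C^n$ of Proposition~\ref{dict} is proper and injective,
with image $\Sigma$. If a tangent vector has $\dot\z=0$ and all $\dot E_i=0$,
then $\dot f$ and $\dot g$ solve (\ref{ode}) and hence lie in $V$, so the vector
is zero. Thus the map is an embedding. \epf

Call $\z$ a {\it simple branch point} if it has exactly $N-1$ classes. Exactly
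two sheets meet there, and since $\Sigma$ is smooth, a small loop interchanges
them. The elements of $G$ obtained by transporting such interchanges along
paths in $U$ will be called {\it elementary transpositions}. Their set is
invariant under conjugation in $G$.

\section{Four critical points: a plane curve}\label{S3}

In Secs.~\ref{S3} and \ref{S4} we take $n=4$ and $N\geq 2$.

\subsection{A tridiagonal pencil}\label{s31}
Put $e_i=m_i+1$ and $A_{il}=4\Omega_{il}+e_i^2+e_l^2-1$, so that
$A_{il}=(a+1)^2$ on $L_a\subset L_{m_i}\otimes L_{m_l}$. On $\Inv(\m)$ define
$$
A=A_{12},\qquad B=A_{13}-A_{14},\qquad F(E,\la)=\det(E-A-\la B).
$$
Since $A$ and $B$ preserve a lattice, $F\in\Z[E,\la]$. The operator
$A_{12}+A_{13}+A_{14}$ is scalar. Hence, with $u_l=1/(z_1-z_l)$,
\begin{equation}\label{lambda}
8H_1=(2u_2-u_3-u_4)(A+\la B)+{\rm scalar},\qquad
\la=\frac{u_3-u_4}{2u_2-u_3-u_4}.
\end{equation}
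Here $\la$ is a linear-fractional function of the cross-ratio, and collisions of
points correspond to $\la=0,\pm1$. By (\ref{sums}), the other $H_i$ are affine
functions of $H_1$. Therefore $G$ is the monodromy group of the roots of
$F(\,\cdot\,,\la)$.

\medskip
Set
$$
(\theta_1,\theta_2,\theta_3,\theta_4)=(e_1-e_2,\ e_1+e_2,\ e_3-e_4,\ e_3+e_4),
$$
$$
\theta_-=\max(|\theta_1|,|\theta_3|),\quad \theta_+=\min(\theta_2,\theta_4),\quad
\Theta=\prod_i\theta_i,\quad Q(\mu)=\prod_i(\mu^2-\theta_i^2).
$$
By the Clebsch--Gordan rule, $A$ has the simple eigenvalues $\nu^2$, where the
{\it index} $\nu$ runs over $\theta_-+1,\theta_-+3,\dots,\theta_+-1$. In
particular $2N=\theta_+-\theta_-$. The classical three-term recurrence for
$6j$-symbols, written in these variables, reads as follows.

\begin{prop}\label{racah}{\rm(\cite{SG})}\quad
In a suitable eigenbasis of $A$, the matrix of $B$ is real, symmetric and
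tridiagonal. Its diagonal entry at $\nu$, and the square of its entry joining the
indices $\mu-1$ and $\mu+1$, are
$$
\beta(\nu)=-\frac{\Theta}{\nu^2-1},\qquad
\rho(\mu)=\frac{Q(\mu)}{4\mu^2(\mu^2-1)}>0 .
$$
If $\Theta=0$, which includes the case when $\nu=1$ occurs, then $\beta=0$.
\hfill$\triangleleft$
\end{prop}

It follows that $B$, and $A+\la B$ for every real $\la$, have simple spectrum.
So $F$ has no repeated factor, and the projective curve $F=0$ is smooth at
infinity and over real $\la$. Over the other $\la$ it is smooth by
Proposition~\ref{smooth} and (\ref{lambda}). A smooth projective plane curve is
irreducible, so $G$ is transitive.

\subsection{The proof of primitivity}\label{s32}

\begin{prop}\label{prim} The group $G$ is primitive. \end{prop}

\pf Suppose that $G$ preserves a partition of the roots into $t\geq2$ parts of
size $q\geq2$. Assign to a point of the curve the $j$-th elementary symmetric
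function $s_j$ of the roots in its part. This function is locally bounded on the
smooth affine curve, so $s_j=\sum_{i<N}a_i(\la)E^i$ with polynomial $a_i$. As
$\la\to\infty$, we have $s_j=O(\la^j)$, while the $N$ ratios $E/\la$ have distinct
limits. Inverting a Vandermonde matrix gives $a_i\la^i=O(\la^j)$. So $s_j$ has
degree at most $j$ in $E$.

For $j<q$ and generic $\la$, this polynomial in $E$ takes one value at $q$
distinct points, so it does not depend on $E$. Take $\la=0$, and let
$x_0<\dots<x_{N-1}$ be the numbers $\nu^2$. We conclude that the parts are level
sets of one real polynomial $P$ of degree $q$, and that they have equal sums.

By Rolle's theorem, $P$ has $q$ intervals of monotonicity, and each contains one
point of each part. The $i$-th interval therefore contains
$x_{it},\dots,x_{it+t-1}$, where $0\leq i<q$. The first and last of these points
belong to the two extreme level sets, in an order that alternates with $i$.
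Comparing the sums of these two level sets, we obtain
$$
\sum_{i=0}^{q-1}(-1)^i(x_{it+t-1}-x_{it})=0.
$$
This is impossible, since the differences are positive and strictly increase
with $i$. \epf

By Jordan's theorem, a primitive group containing a transposition is the
symmetric group. So for $n=4$ it remains to find a simple branch point, that is,
a value $\la_0$ for which $F(\,\cdot\,,\la_0)$ has exactly $N-1$ distinct roots.

\section{A simple branch point: $p$-adic estimates}\label{S4}

We may look for $\la_0$ in $\overline\Q_p$. Indeed, $\la_0$ is a root of the
discriminant of $F$, hence algebraic over $\Q$, and an embedding of $\Q(\la_0)$
in $\C$ preserves the number of distinct roots. Let $v$ be the valuation with
$v(p)=1$. The words ``integral'' and ``unit'' refer to $\Z_p$.

\subsection{Resonant pairs}\label{s41}
Let $J=[\theta_-+2,\theta_+-2]$, and let $p$ be a prime such that
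\begin{equation}\label{hyp}
p\geq5,\qquad p>N,\qquad J\text{ contains exactly one multiple $\eps$ of $p$}.
\end{equation}
Put $r=v(\eps)$. For distinct indices, $|\nu-\nu'|/2<p$ and $(\nu+\nu')/2\in J$.
So $\nu^2\equiv\nu'^2\pmod p$ exactly when $\{\nu,\nu'\}=\{\eps\pm\ell\}$ for
some $\ell$. The possible $\ell$ are $\ell_0,\ell_0+2,\dots$, up to a bound not
exceeding $N-1$. Here $\ell_0=2$ if $\eps$ is an index, and $\ell_0=1$ otherwise.

Let $E_\nu(\la)=\nu^2+\sum_{i\geq1}f_i(\nu)\la^i$ be the roots of $F$ in
$\Q[[\la]]$. By Hensel's lemma, $F$ splits over $\Z_p[[\la]]$ into linear factors
and one quadratic factor for each $\ell$. The latter has discriminant
$$
D_\ell(\la)=(E_{\eps+\ell}-E_{\eps-\ell})^2
=\Bigl(\sum_i g_i\la^i\Bigr)^2=\sum_i b_i\la^i\in\Z_p[[\la]],
$$
where $g_0=4\ell\eps$ and $g_i=f_i(\eps+\ell)-f_i(\eps-\ell)$. In particular
$v(b_0)=2r$. When $v(\la)>0$, roots of different factors have different residues.
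So it suffices to find a zero of $D_{\ell_0}$, with $v(\la)>0$, at which no other
$D_\ell$ vanishes.

\medskip
The usual perturbation expansion for a tridiagonal matrix expresses $f_i(\nu)$ as
a polynomial over $\Z$ in the entries $\beta(\nu')$, $\rho(\mu)$ with
$|\nu'-\nu|<i$, $|\mu-\nu|<i$, and in the numbers $1/(\nu^2-\nu'^2)$ for indices
with $0<|\nu'-\nu|\leq i$. Its first terms are
\begin{equation}\label{f12}
f_1(\nu)=\beta(\nu),\qquad
f_2(\nu)=\frac{\rho(\nu-1)}{4(\nu-1)}-\frac{\rho(\nu+1)}{4(\nu+1)} .
\end{equation}
At an extreme index one term of $f_2$ is absent. For $\nu\geq3$ the formula
accounts for this, since $Q(\theta_\pm)=0$. Both expressions in (\ref{f12}) are
even rational functions of $\nu$.

An entry $\beta(\nu)$ or $\rho(\mu)$ is integral unless one of the factors
$\nu\pm1$, respectively $\mu,\mu\pm1$, of its denominator equals $\eps$. Indeed,
the only factors outside $J$ are $\theta_\pm$, which cancel against $\Theta$, and
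$\theta_-+1$, $\theta_+-1$, which cancel against the factors $\mu+\theta_-$,
$\mu+\theta_+$ of $Q(\mu)$. If $\ell_0=2$, the only entries in doubt are
$\rho(\eps\pm1)$, and these are integral when $v(Q(1))\geq r$.

\begin{lemma}\label{outer}
Let $\ell>\ell_0$. Then $D_\ell(\la)\neq0$ in each of the following cases:
\begin{itemize}
\item $\ell_0=1$ and $v(\la)\geq r$;
\item $\ell_0=2$ and $v(\la)>r/2$;
\item $\ell_0=2$, $v(Q(1))\geq r$ and $v(\la)\geq r/2$.
\end{itemize}
\end{lemma}

\pf Since $3\leq\ell\leq p-2$, the numbers $\ell\pm1$ are units. As $f_1$ is
even, $g_1\in\eps\Z_p$. If $\ell_0=1$, then $g_2$ is integral by the remarks
above. So $b_1\in\eps^2\Z_p$ and $b_2\in\eps\Z_p$.

If $\ell_0=2$, then $\ell$ is even and $4\leq\ell\leq p-3$, so $\ell$ and
$\ell\pm2$ are units too. As $f_2$ is even, $g_2\in\eps\Z_p$. The coefficient
$g_3$ does not involve $\rho(\eps\pm1)$ and is integral. So
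$b_1,b_2\in\eps^2\Z_p$ and $b_3\in\eps\Z_p$. If $v(Q(1))\geq r$, then $g_4$ is
integral as well, and $b_4\in\eps\Z_p$.

In each case $v(b_i\la^i)>2r=v(b_0)$ for all $i\geq1$. \epf

\subsection{A criterion}\label{s42}

\begin{prop}\label{crit}
Assume {\rm(\ref{hyp})}. If at most one of $\theta_1^2,\dots,\theta_4^2$ is
congruent to $(\ell_0-1)^2$ modulo $p$, then there is a simple branch point.
\end{prop}

\pf We find a zero of $D_{\ell_0}$ in the range covered by Lemma~\ref{outer}. By
the Newton polygon, if $v(b_i)<2r$, there is a zero with
$v(\la)\geq(2r-v(b_i))/i$.

\medskip
1) Let $\ell_0=1$. By (\ref{f12}), $g_1=4\Theta/(\eps(\eps^2-4))$, and
$g_2-\rho(\eps)/(2\eps)$ is integral. Therefore, modulo $p$,
$$
b_1\equiv-8\Theta,\qquad
b_2\equiv\frac{16\Theta^2}{\eps^2(\eps^2-4)^2}+\frac{Q(\eps)}{\eps^2(\eps^2-1)}
\equiv\sum_i\prod_{l\neq i}\theta_l^2-\frac{\Theta^2}2 .
$$
If $p$ divides no $\theta_i$, then $b_1$ is a unit. If it divides exactly one,
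then $b_2$ is a unit. So there is a zero with $v(\la)\geq r$.

\medskip
2) Let $\ell_0=2$. Then $g_1\in\eps\Z_p$. Also $f_2(2+t)=Q(1)/(32t)+\psi(t)$,
where $\psi$ is a quotient of integer polynomials whose denominator is a unit at
$t=0$. Since $g_2=f_2(2+\eps)-f_2(2-\eps)$, we get
\begin{equation}\label{b2}
b_2=g_1^2+16\eps g_2\equiv Q(1)\pmod{\eps^2\Z_p}.
\end{equation}
If $v(Q(1))<r$, this gives a zero with $v(\la)>r/2$.

\medskip
3) Let $\ell_0=2$ and $v(Q(1))\geq r$. By hypothesis, $1$ is a simple root of $Q$
modulo $p$. Rescale the basis so that the off-diagonal entries of $B$ are $1$ and
$\rho(\mu)$. Then $B$ is integral, and we reduce modulo $p$. Let $P$ be the
coordinate projection onto the indices $\eps\pm2$. On the rank two invariant
submodule corresponding to this pair, $A+\la B$ acts as
$$
4+\la\,PBP+\la^2\,PB(4-A)^{-1}(1-P)BP+O(\la^3).
$$
Since $\beta$ is even, $PBP$ is scalar. In the coefficient of $\la^2$, the indices
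$\eps\pm4$ contribute the diagonal entries $-\rho(\eps\pm3)/12$, which agree
modulo $p$. (If such an index is absent, the corresponding value of $\rho$ is
zero.) The index $\eps$ contributes a matrix of rank at most one and trace
$$
\tfrac14\bigl(\rho(\eps+1)+\rho(\eps-1)\bigr)
=\frac{\chi(\eps)-\chi(-\eps)}{4\eps}\equiv\frac{Q'(1)}{16},
\qquad \chi(t)=\frac{Q(1+t)}{4(1+t)^2(2+t)} .
$$
Hence $b_4\equiv(Q'(1)/16)^2$ is a unit, and there is a zero with
$v(\la)\geq r/2$. \epf

\subsection{The choice of a prime}\label{s43}

\begin{prop}\label{ns}{\rm(\cite{NS})}\quad
Let $x>100$ and $h\geq2$, and let $x,x+1,\dots,x+h-1$ all be composite. Then one
of them has a prime factor greater than $4.42h$, unless $h=2$ and
$x\in\{125,224,2400,4374\}$, or $h=3$ and $x=350$. \hfill$\triangleleft$
\end{prop}

\begin{lemma}\label{prime}
Let $e>k\geq3$ be integers, $(k,e)\neq(4,6),(4,7)$. Then there are an integer $i$
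and a prime $p\mid e+i$ such that $1\leq|i|\leq k-1$ and $p\geq k+|i|$, and such
that $|i|\geq2$ if $k$ is even.
\end{lemma}

\pf The inequality $p\geq k+|i|$ holds whenever $p\geq2k-1$, and whenever
$p=e+i$ with $i>0$.

Let $k=3$. One of the pairs $e\pm1$, $e\pm2$ consists of coprime odd numbers
greater than $1$. One of these has a prime factor $\geq5$.

Let $k\geq4$. We are done unless the $k-2$ numbers $e+2,\dots,e+k-1$ are composite
and have no prime factor $\geq2k-1$. Since $4.42(k-2)>2k-1$,
Proposition~\ref{ns} then gives $e+2\leq100$. (Its exceptional runs contain a
multiple of $7$ when $k=4$, and a multiple of $13$ when $k=5$.) Inspection of the
composite numbers below the prime $101$ leaves only
$$
k=4,\quad e=6,7,13,22,78;\qquad\qquad k=5,\quad e=6,12,46 .
$$
For $k=4$ and $e=13,22,78$, take $e+i=11,19,76$ and $p=11,19,19$. For $k=5$, take
$p=e+1$. \epf

\subsection{The proof of the theorem for $n=4$}\label{s44}
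The discriminant of $F$ is a real polynomial of degree $N(N-1)$ without real
roots. Since the curve is smooth, its order at $\la_0$ is $N$ minus the number
of distinct roots of $F(\,\cdot\,,\la_0)$. For $N=2,3$ these orders are at most
$2$, and their sum over the upper half-plane is odd. So one of them equals $1$.

\medskip
Now let $k=N-1\geq3$. From $2N=\theta_+-\theta_-$ we get
$N=\min_i\min(e_i,\,d+1-e_i)$. The Regge substitution $e_i\mapsto d+1-e_i$,
$1\leq i\leq4$, preserves $Q,\Theta,\theta_\pm$, and hence $F$. Renumbering the
points does not affect the existence of a simple branch point. So we may assume
$e_4=N$. Then, for every ordering of the first three points,
$$
\theta_\pm=e_3\pm N,\qquad J=[e_3-k+1,\,e_3+k-1].
$$
Under (\ref{hyp}), the four numbers $\theta_+-\eps\pm(\ell_0-1)$,
$\theta_--\eps\pm(\ell_0-1)$ are even, nonzero, and less than $2p$ in absolute
value. So neither $\theta_3^2$ nor $\theta_4^2$ is congruent to $(\ell_0-1)^2$.
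Thus Proposition~\ref{crit} applies unless
\begin{equation}\label{bad}
e_1e_2\equiv0,\qquad e_1^2+e_2^2\equiv(\ell_0-1)^2\pmod p .
\end{equation}

Suppose first that $k=4$ and $e_1,e_2,e_3\in\{6,7\}$. Since $\sum e_i$ is even,
we may take $(e_1,e_2,e_3)$ to be $(6,6,7)$ or $(7,7,7)$. Then $p=7$ satisfies
(\ref{hyp}) with $\ell_0=2$, and (\ref{bad}) fails.

Otherwise, after renumbering, Lemma~\ref{prime} applies to $e=e_3$. Its prime $p$
is at least $k+2$, and $e_3+i$ is its only multiple in $J$. So (\ref{hyp}) holds.
Moreover,
\begin{equation}\label{off}
e_3\not\equiv0,\qquad\text{and}\qquad e_3\not\equiv\pm1\ \text{ if $k$ is even}.
\end{equation}
We are done unless $p\mid e_1e_2$, say $p\mid e_1$. In that case interchange the
points $1$ and $3$. Then (\ref{hyp}) holds with the same $p$ and with $\eps=e_1$.
Now $\ell_0=1$ for odd $k$ and $\ell_0=2$ for even $k$. Condition (\ref{bad})
becomes $e_2e_3\equiv0$, $e_2^2+e_3^2\equiv(\ell_0-1)^2$, which contradicts
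(\ref{off}). So a simple branch point exists, and $G=S_N$ by
Proposition~\ref{prim}. \epf

\subsection{Three equal multiplicities}\label{s45}
The next lemma will be needed for $n=5$.

\begin{lemma}\label{equal}
Let $m\geq2$ be even, and for $j=0,2,\dots,2m$ let $F_j$ be the polynomial $F$ of
the weights $(m,m,m,j)$. For some $j_0\geq m$, there is a simple branch point of
$F_{j_0}$ at which every other $F_j$ has only simple roots.
\end{lemma}

\pf For $m=2$ take $\la^2=-1/3$. By Proposition~\ref{racah}, $F_4=(E-17)^2$ and
$F_2=(E-35/3)^3-40960/27$, while $F_0$ is linear.

For $m\geq4$ put $e=m+1$ and $y=j+1$; both are odd. Bertrand's postulate gives a
prime $p$ with $e<p<2e-2$. For every $j$ we have $N\leq e$ and
$J\subset[2,2e-2]$. If $p\notin J$, then $F_j$ has simple roots whenever
$v(\la)>0$. If $p\in J$, then (\ref{hyp}) holds with $\eps=p$ and $\ell_0=2$. By
Lemma~\ref{outer}, only $D_2$ can vanish when $v(\la)=1$. Since $\beta=0$, the
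series $D_2$ is even in $\la$. So for $v(\la)=1$, formula (\ref{b2}) gives
$$
D_2(\la)\equiv64p^2+T(y)\la^2\pmod{p^4},
$$
$$
T(y)=Q(1)=(1-4e^2)\bigl(y^4-(2e^2+2)y^2+(e^2-1)^2\bigr).
$$
The numbers $1-4e^2$ and $e^2-1$ are units.

Take $j_0=p-1$. For this weight $p\in J$ and $T(p)$ is a unit, so $D_2$ has a zero
$\la_0$ with $v(\la_0)=1$. It is a simple branch point. If another $F_j$ had a
multiple root at $\la_0$, then $T(y)\equiv T(p)\pmod{p^2}$. As $y\neq p$ and
$y<2p$, this means $p^2\mid y^2-2e^2-2$. But this integer is congruent to $5$
modulo $8$ and has absolute value less than $2p^2$, while $0,\pm p^2$ are
congruent to $0,\pm1$. \epf

\section{More critical points: clusters}\label{S5}

Let $n\geq5$ and $N\geq2$. By induction, we assume the theorem for fewer than $n$
critical points, counting infinity if it is critical.

\subsection{Admissible weights}\label{s51}
By a {\it string} we mean a set $\{a,a+2,\dots,b\}$. The highest weights occurring
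in a tensor product of irreducible modules form a string. Its least element does
not exceed the largest weight of a factor. Call $a$ {\it admissible} for the pair
$\{i,l\}$ if $L_a$ occurs both in $L_{m_i}\otimes L_{m_l}$ and in the product of
the other factors. These weights form a string, and they label the eigenvalues of
$\Omega_{il}$ on $\Inv(\m)$.

\begin{lemma}\label{string}
Consider a list $\m$ of at least four positive weights.
\begin{itemize}
\item[(a)] If $a$ and $a+2$ are admissible for $\{1,2\}$, then both remain
admissible in the list $(m_1,m_2,m_3,j)$ for some $j$ occurring in
$\bigotimes_{i\geq4}L_{m_i}$.
\item[(b)] If $\dim\Inv(\m)\geq2$, then every $l$ belongs to a pair with at least
two admissible weights.
\end{itemize}
\end{lemma}

\pf (a) The strings of $L_a\otimes L_{m_3}$, $L_{a+2}\otimes L_{m_3}$ and
$\bigotimes_{i\geq4}L_{m_i}$ meet pairwise, so they have a common element.

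(b) The generic joint spectrum is simple, so some $\Omega_{il}$, say
$\Omega_{12}$, is not scalar. It suffices to treat $l=3$. By (a),
$\dim\Inv(m_1,m_2,m_3,j)\geq2$ for some $j$ as above. This dimension is the number
of weights admissible for $\{1,3\}$ in the shorter list, and these are admissible
in $\m$ too. \epf

\subsection{A cluster and its centres}\label{s52}
Take a set $K\subset\{1,\dots,n\}$ with $2\leq|K|\leq n-3$, and put
$$
z_i=z+\delta w_i\quad(i\in K),
$$
where $\w=(w_i)$ is generic and fixed, and $\delta$ is small. Let $M_j$ be the
space of singular vectors of weight $j$ in $\bigotimes_{i\in K}L_{m_i}$. Let
$h_i$, $i\in K$, be the Gaudin operators of the points $\w$. The space
$\bigoplus_jM_j$ has a basis of their common eigenvectors
$\xi_\alpha\in M_{j(\alpha)}$ with distinct joint eigenvalues. For a fixed $j$
this is Proposition~\ref{dict} together with the generic count, and different
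$j$ are distinguished by $\sum w_ih_i$. Accordingly,
$$
\Inv(\m)=\bigoplus_\alpha I_\alpha,\qquad
I_\alpha\cong\Inv\bigl((m_l)_{l\notin K},\,j(\alpha)\bigr).
$$
We call the list on the right the {\it reduced problem} of $\alpha$.

For $j\geq1$ consider the operator on $M_j$
$$
\Phi_j(\w)=\frac1{c(j)}\sum_{i,l\in K}w_i\Omega_{il}
=\frac1{c(j)}\sum_{i\in K}\bigl(w_i^2h_i+w_ic(m_i)\bigr).
$$
Its eigenvalue $\phi_\alpha$ on $\xi_\alpha$ is the {\it centre} of $\alpha$. Put
$\phi_\alpha=0$ if $j(\alpha)=0$.

\begin{lemma}\label{cluster}
For small $\delta$, the $I_\alpha$ deform holomorphically to subspaces
$I_\alpha(\delta)$ invariant under all Gaudin operators. For $l\notin K$, the
restriction of $H_l$ to $I_\alpha(\delta)$ equals, in a holomorphic frame and up
to $O(\delta^2)$, the operator $H_l$ of the reduced problem with its last point
at $z+\delta\phi_\alpha$. This holds locally uniformly in the distinct points
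$z$ and $z_l$, $l\notin K$.
\end{lemma}

\pf For $i\in K$, the commuting operators $\delta H_i=h_i+O(\delta)$ are
holomorphic at $\delta=0$. Their spectral projections define $I_\alpha(\delta)$.
Let $P$ be the projection onto $I_\alpha$ along the other summands, and use it to
identify $I_\alpha(\delta)$ with $I_\alpha$. The inverse map is $1+\delta C$ with
$PC=0$, so $H_l$ acts as $PH_lP+\delta PH_lC$. At $\delta=0$ the operator $H_l$
commutes with $P$. Hence the second term is $O(\delta^2)$.

The cluster contributes to $H_l$ the sum
$$
\sum_{i\in K}\Omega_{li}
\Bigl(\frac1{z_l-z}+\frac{\delta w_i}{(z_l-z)^2}\Bigr)+O(\delta^2).
$$
For $X\in sl_2$, let $X^{(i)}$ denote its action in the $i$-th factor. Compress
$\sum_{i\in K}w_iX^{(i)}$ to the copy of $L_j$ generated by $\xi_\alpha$. This
gives an equivariant map $sl_2\to{\rm End}\,L_j$, which must be a multiple of the
usual action. Contracting with $\Omega$ shows that the multiple is $\phi_\alpha$.
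The lemma follows. \epf

The sheets belonging to $I_\alpha(\delta)$ form the {\it block} $\alpha$. Take a
loop along which all reduced problems have simple spectrum. For small
$\delta\neq0$ it gives a loop in $U$, which preserves each block and permutes it
as in the reduced problem. By induction, such loops realize every permutation of
any one block.

\subsection{The centres are distinct}\label{s53}

\begin{lemma}\label{centres}
Suppose that $K$ is not a pair of points of equal weights. Then for generic $\w$
the centres $\phi_\alpha$ with $j(\alpha)\geq1$ are pairwise distinct.
\end{lemma}

\pf The operator $\Phi_j(\w)$ is linear in $\w$. At the $i$-th coordinate vector
its eigenvalues are
\begin{equation}\label{spec}
\frac12+\frac{c(m_i)-c(a)}{2c(j)},
\end{equation}
where $a$ runs over the weights common to $L_{m_i}\otimes L_j$ and
$\bigotimes_{l\in K\setminus i}L_{m_l}$.

If $\dim M_j\geq2$, apply Lemma~\ref{string}(b) to the last entry of the list
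$((m_i)_{i\in K},j)$. For some $i$ there are at least two values of $a$, so
$\Phi_j$ is not scalar. By induction, varying $\w$ permutes the eigenlines in
$M_j$ by the full symmetric group. If two of their centres coincided identically,
all would coincide. So, for every $M_j\neq0$, the operator $\Phi_j$ has
generically simple spectrum, and its characteristic polynomial is irreducible
over $\C(\w)$.

Consequently, if $\Phi_j$ and $\Phi_{j'}$ share an eigenvalue for generic $\w$,
their characteristic polynomials agree for all $\w$. We show that then $j=j'$.

\medskip
1) Let $\dim M_j\geq2$, and choose $i$ as above. Let $a$ and $a'$ be the least
weights in (\ref{spec}) for $j$ and $j'$. Since $c(a+2)-c(a)=2(a+2)$, comparison
of the two largest eigenvalues gives
$$
\frac{c(m_i)-c(a)}{c(j)}=\frac{c(m_i)-c(a')}{c(j')},\qquad
\frac{a+2}{c(j)}=\frac{a'+2}{c(j')} .
$$
The quotient of the left-hand sides is $c(m_i)/(a+2)-a/2$, which strictly
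decreases in $a$. So $a=a'$ and $j=j'$.

\medskip
2) Let $\dim M_j=1$. Choose $i\in K$ with $m_i$ largest, and put
$s=\sum_{l\in K\setminus i}m_l$. The string $\{|j-m_i|,\dots,j+m_i\}$ has a single
element $a$ in common with the string of $\bigotimes_{l\in K\setminus i}L_{m_l}$.
The latter ends at $s$ and starts at or below $m_i$. If $a<s$, then $a=j+m_i$,
and $a-2$ would lie in both strings. So $a=s$, and likewise for $j'$.

By (\ref{spec}), either $j=j'$ or $m_i=s$. If $m_i=s$, then $|K|\geq3$ by
hypothesis, so $s-2$ lies in the second string. This forces
$|j-m_i|=|j'-m_i|=s$, and hence $j=j'=2s$. \epf

\subsection{Transpositions inside a block}\label{s54}
Call two sheets over a point of $U$ {\it equivalent} if they coincide or are
interchanged by an elementary transposition. By invariance under conjugation,
this is an equivalence relation, and it is preserved along paths in $U$. We call
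its equivalence classes {\it cells}. Both assertions of the theorem follow once
we show that there is only one cell.

\begin{prop}\label{block}
Let $|K|=n-3$. Fix generic $\w$, $z$ and $(z_l)_{l\notin K}$, and let
$\delta\neq0$ be small.
\begin{itemize}
\item[(a)] If $K$ is not a pair of points of equal weights, then every block lies
in a cell.
\item[(b)] If $\m=(m,m,m,m,m)$, then the block of the weight $j_0$ from
Lemma~{\rm\ref{equal}} lies in a cell.
\end{itemize}
\end{prop}

\pf Say $K=\{4,\dots,n\}$. Every permutation of a block is realized by the
monodromy. So for a block $\alpha$ with at least two sheets, it suffices to find
one elementary transposition inside it. We vary $z$ only. By Sec.~\ref{s44}, the
reduced problem of $\alpha$ has a simple branch point $z=z^*$.

Let $\gamma$ be any block whose reduced operator $H_1$ has, at $z^*$, an
eigenvalue $E^*$ of multiplicity $q\geq2$. Then $j(\gamma)\geq1$. The reduced
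spectral curve is smooth, so near $(E^*,z^*)$ it is a graph $z=\psi(E)$, where
$\psi-z^*$ vanishes to order $q$ at $E^*$. By Lemma~\ref{cluster} and the
implicit function theorem, the nearby eigenvalues of $H_1$ on $I_\gamma(\delta)$
are given by
$$
z+\delta\phi_\gamma=\psi(E)+\delta^2\psi_1(E,\delta),
$$
with $\psi_1$ holomorphic. Multiple eigenvalues are critical points of the
right-hand side. At these points $(E-E^*)^{q-1}=O(\delta^2)$, so they occur only
for
\begin{equation}\label{shift}
z=z^*-\delta\phi_\gamma+O(\delta^2).
\end{equation}
For $\gamma=\alpha$ there is exactly one such critical point, and it is
nondegenerate. In case (a), Lemma~\ref{centres} and (\ref{shift}) show that $H_1$
has simple spectrum on every other block at the corresponding $z$. In case (b) we
choose $z^*$ by Lemma~\ref{equal}, and no $\gamma\neq\alpha$ occurs. Sheets of
different blocks are separated by the $H_i$, $i\in K$. We have thus found a simple
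branch point at which two sheets of the block $\alpha$ meet. \epf

\subsection{The proof of the theorem for $n\geq5$}\label{s55}
For small $\eta>0$, consider the connected set
$$
U'=\{\z\in U:\ |z_1-z_2|<\eta\,|z_1-z_l|\ \text{ for all }l\geq3\}.
$$
On $U'$ the operator $(z_1-z_2)H_1$ is close to $\Omega_{12}$. So every sheet has
a {\it label} $a$, a weight admissible for $\{1,2\}$. The sheets with label $a$
form the {\it column} $a$. The columns are the blocks of the cluster $\{1,2\}$.
Hence the monodromy group $\Gamma$ over $U'$ preserves each column and induces
the full symmetric group on it.

Call $a$ {\it good} if the column $a$ lies in a cell. This does not depend on the
point of $U'$. It holds if the column has only one sheet, and also if it contains
two distinct equivalent sheets. The cell of a good column is $\Gamma$-invariant,
so it is a union of columns. Therefore:

\medskip\noindent
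$(*)$\quad {\it If $a$ is good and, at some point of $U'$, a sheet with label $a$
is equivalent to one with label $a'$, then the columns $a$ and $a'$ lie in the
same cell.}

\medskip
For the cluster $\{4,\dots,n\}$, with $z_1$ close to $z_2$, a block of weight $j$
contains sheets with all labels admissible in the list $(m_1,m_2,m_3,j)$. This
follows from Lemma~\ref{cluster}.

\medskip
1) Suppose that $n\geq6$, or that $n=5$ and the weights are not all equal. We
first find a good label.

If $n\geq6$, number the points so that $\{n-1,n\}$ has at least two admissible
weights. By Lemma~\ref{string}(a), the cluster $\{1,\dots,n-3\}$ has a block with
at least two sheets. They are equivalent by Proposition~\ref{block}(a). Choose
$w_1$ close to $w_2$, so that $\z\in U'$. On this block $(z_1-z_2)H_1$ tends to a
scalar as $\delta\to0$. So its sheets have a common label, and this label is
good.

If $n=5$, number the points so that $m_4\neq m_5$. If $m_1\neq m_2$, all labels
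are good by Proposition~\ref{block}(a). If $m_1=m_2$, the least label is the least
highest weight in $L_{m_3}\otimes L_{m_4}\otimes L_{m_5}$. It is either $0$ or the
largest of $m_3,m_4,m_5$ minus the other two. In both cases its multiplicity is
one, so it is good.

Now let $a$ and $a+2$ be any two consecutive labels. By Lemma~\ref{string}(a),
some block of the cluster $\{4,\dots,n\}$ contains sheets with both labels. These
are equivalent by Proposition~\ref{block}(a). The labels form a string, so $(*)$
shows that there is only one cell.

\medskip
2) Let $\m=(m,m,m,m,m)$; then $m$ is even. By the symmetry of the weights, the
label $j$ is good if and only if the block of weight $j$ of the cluster $\{4,5\}$
lies in a cell. For $j\geq m$, this block contains sheets with all even labels
from $j-m$ to $2m$.

By Proposition~\ref{block}(b), $j_0$ is good. The block $j_0$ contains the labels
$j_0$ and $m$, so $m$ is good by $(*)$. Hence the block $m$ lies in a cell. It
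contains all labels, and by $(*)$ there is only one cell. \epf

\section{Comments}\label{S6}

\subsection{Schubert problems of lines}\label{s61}
The Galois group of a Schubert problem is the monodromy group of its solutions as
all the flags vary, \cite{H}, \cite{V}. The following statement is the conjecture
of \cite{BMS} over $\C$.

\begin{cor}
Every Schubert problem in the Grassmannian of two-dimensional subspaces of
$\C^{d+1}$ has the full symmetric group as its Galois group.
\end{cor}

\pf Identify $\C^{d+1}$ with the polynomials of degree $\leq d$. Impose the $i$-th
condition $\sigma_{a_i,b_i}$, $a_i\geq b_i$, with respect to the flag given by the
order of vanishing at $z_i$. Division by $\prod(x-z_i)^{b_i}$ identifies the
solutions with the classes of degree $d-\sum b_i$ and multiplicities
$m_i=a_i-b_i$. Since $\sigma_{a,b}=\sigma_{1,1}^{\,b}\sigma_{a-b}$, their number
$N$ for $\z\in U$ is the intersection number of the problem, \cite{S}. So these
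flags lie in the locus where the solutions form an unramified covering, and the
Galois group contains $G=S_N$. \epf

\subsection{Fields of definition}\label{s62}
The covering is defined over $\Q$, so its Galois group over $\Q(\z)$ is also
$S_N$. By Hilbert's irreducibility theorem, for $\z\in\Q^n$ outside a thin set,
the group ${\rm Gal}(\overline\Q/\Q)$ permutes the $N$ classes by $S_N$. If
$N\geq5$, no rational function of such a type has coefficients expressible in
radicals. By Proposition~\ref{dict}, the same holds for the joint eigenvalues of
the $sl_2$ Gaudin model.

\subsection{Related methods}\label{s63}
The monodromy along real configurations and their degenerations has a
combinatorial description, by jeu de taquin and by the cactus group; see
\cite{P}, \cite{Ry}, \cite{W}. The result of \cite{LR} rests on this description.
For four points the eigenvalues stay real and distinct along the real line, so
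real paths can only preserve or reverse their order. This is why we need non-real
branch points.

Combining a transitivity property with a simple branch point is the method of
J.~Harris \cite{H}. The use of colliding points in the Gaudin model goes back to
\cite{RV}. For the Lam\'e equation, smoothness of the analogous plane curves was
proved in \cite{EGMP}. The idea of obtaining Galois groups from large prime factors
of consecutive integers comes from I.~Schur's work on Laguerre polynomials.

\subsection{An open question}\label{s64}
For each type with $N\geq2$ we have found one simple branch point. We do not know
whether, for $n=4$, all branch points are simple, that is, whether the
discriminant of $F$ always has $N(N-1)$ distinct roots.

\end{document}
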